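\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{convention*}{Convention}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\xx}{\mathbf x}
\newcommand{\yy}{\mathbf y}
\newcommand{\zz}{\mathbf z}
\newcommand{\ww}{\mathbf w}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\0}{\mathbf 0}
\newcommand{\MM}{\mathcal M}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Id}{Id}

\begin{document}
\title{Dirichlet's theorem with an arbitrary target}
\author{Claude}
\date{Autonomous unpublished manuscript}

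\begin{abstract}
We determine asymptotically, for every norm on $\R^d$, the best constant in the inhomogeneous form of Dirichlet's theorem. There exists $\xx\in\R^d$ such that for \emph{every} large $Q$, balls centered at $\xx,2\xx,\ldots,Q\xx$ cover the torus $\R^d/\Z^d$ with density $O(d^2\log\log d)$. For the max norm, the best constant is therefore $1/2+O(\log d/d)$. The same holds, with density $O((m+n)^2\log(m+n))$, for systems of $m$ linear forms in $n$ variables. These results follow from a theorem on orbits which avoid an arbitrary set of lattices. It bounds the Hausdorff codimension of such orbits linearly in the measure of the set, with absolute constants, and is sharp up to an absolute factor.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\in\N$ and a norm $\|\cdot\|$ on $\R^d$, and let $v$ be the volume of its unit ball. In the form given to it by Minkowski, Dirichlet's theorem says that for every $\xx\in\R^d$ and every large $Q\in\N$, there are $1\leq q\leq Q$ and $\pp\in\Z^d$ with
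\begin{equation}
\label{dirichlet}
\|q\xx-\pp\|\leq 2(vQ)^{-1/d}.
\end{equation}
Fishman and Simmons \cite{FS} determined which powers of $q$ and $Q$ can appear on the right hand side of such a statement. In this paper we vary the left hand side. We ask that the multiples of $\xx$ approximate every target $\yy\in\R^d$, and not just the origin, still for all large $Q$.

\begin{definition}
\label{definitionkappa}
Given $\xx\in\R^d$ and $Q\in\N$, let
\[
\sigma_\xx(Q)=\min_{\substack{1\leq q\leq Q\\ \pp\in\Z^d}}\|q\xx-\pp\|,
\qquad
\rho_\xx(Q)=\max_{\yy\in\R^d}\;\min_{\substack{1\leq q\leq Q\\ \pp\in\Z^d}}\|q\xx-\pp-\yy\|.
\]
The \emph{inhomogeneous Dirichlet constant} of $\xx$ is $\kappa(\xx)=\limsup_{Q\to\infty}Q^{1/d}\rho_\xx(Q)$. That of the norm is $\kappa=\inf_\xx\kappa(\xx)$.
\end{definition}

Since $Q$ balls of radius $\rho_\xx(Q)$ cover $\R^d/\Z^d$, we always have
\begin{equation}
\label{volumebound}
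vQ\rho_\xx(Q)^d\geq 1,
\end{equation}
and so $\kappa\geq v^{-1/d}$. By the classical transference theorems \cite[Chapter V]{Cassels}, $\kappa(\xx)$ is finite if and only if $\xx$ is badly approximable. Thus the exponent $1/d$ is the right one, and the natural question is: What is the constant?

At a single scale, the analogous question is the lattice covering problem. Rogers \cite{Rogers} showed that there the volume bound is correct up to a subexponential factor, and Ordentlich, Regev, and Weiss \cite{ORW} reduced this factor to $O(d^2)$ for a typical lattice. But a typical $\xx$ is of no use here, since $\kappa(\xx)=\infty$ on a comeager set of full measure. As far as we know, the bounds for $\kappa$ available from transference exceed $v^{-1/d}$ by a factor which grows with $d$. For comparison, Niederreiter's low-dispersion sequences \cite[Chapter 6]{Niederreiter}, which are not of the form $(q\xx)_q$, achieve the constant $1/\log 4=0.721\ldots$ for the max norm, where the volume bound is $1/2$.

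Our main result says that the volume bound is asymptotically exact for every norm:

\begin{theorem}
\label{theorem1}
There is an absolute constant $C$ with the following property. For every $d\geq 2$ and every norm on $\R^d$, there exists $\xx\in\R^d$ such that for all sufficiently large $Q$,
\begin{equation}
\label{main}
\frac{1}{C\log d}\leq vQ\sigma_\xx(Q)^d\leq vQ\rho_\xx(Q)^d\leq Cd^2\log\log(10d).
\end{equation}
The set of such $\xx$ has Hausdorff dimension at least $d-1/\log(d+1)$ in every nonempty open set. In particular, uniformly over all norms,
\begin{equation}
\label{asymptotic}
\kappa=\left(1+O\left(\frac{\log d}{d}\right)\right)v^{-1/d}.
\end{equation}
\end{theorem}

Thus $\kappa\to 1/2$ for the max norm, and $\kappa\sim\sqrt{d/(2\pi e)}$ for the Euclidean norm. For the vectors of Theorem \ref{theorem1}, every target is approximated at every large scale with about half of the error allowed by \eqref{dirichlet}.

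\begin{remark*}
The error term in \eqref{asymptotic} has the correct order. Indeed, every covering of $\R^d$ by equal Euclidean balls has density at least a constant times $d$ \cite{CFR}. So for the Euclidean norm, $v\kappa^d$ lies between constant multiples of $d$ and $d^2\log\log(10d)$. We do not determine its exact order within this range.
\end{remark*}

\begin{remark*}
By \eqref{main} we have $\rho_\xx(Q)\leq(1+O(\log d/d))\sigma_\xx(Q)$, so no target is appreciably harder to approximate than the origin. It follows that the covering radius of $\{\xx,\ldots,Q\xx\}$ in the torus is at most $2+O(\log d/d)$ times its packing radius. No infinite sequence can keep this ratio below a constant less than $2$ \cite{PZ}. The boundedness of the ratio for badly approximable $\xx$ is studied in \cite{DGLPS}, and the ratio $2+o(1)$ for a single lattice goes back to Butler \cite{Butler}.
\end{remark*}

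Theorem \ref{theorem1} is a special case of a result on systems of linear forms. Fix $m,n\in\N$ and norms on $\R^m$ and $\R^n$. Let $\MM$ be the space of real $m\times n$ matrices, and write
\[
N=m+n,\qquad \omega=\frac{mn}{m+n}\cdot
\]
We give $\R^N=\R^m\times\R^n$ the norm $\|(\yy,\zz)\|=\max(\|\yy\|,\|\zz\|)$, and we denote its unit ball by $K$ and the volume of $K$ by $V$. For $A\in\MM$, let
\[
\sigma_A(Q)=\min_{0<\|\qq\|\leq Q}\|A\qq-\pp\|,
\qquad
\rho_A(Q)=\max_{\yy\in\R^m}\;\min_{\|\qq\|\leq Q}\|A\qq-\pp-\yy\|,
\]
where the minima are taken over $(\pp,\qq)\in\Z^m\times\Z^n$. The volume bound now reads $\liminf_{Q\to\infty}VQ^n\rho_A(Q)^m\geq1$.

\begin{theorem}
\label{theorem2}
There is an absolute constant $C$ with the following property. Suppose that $N\geq3$. Then the set of $A\in\MM$ such that for all sufficiently large $Q$,
\begin{equation}
\label{matrices}
VQ^n\rho_A(Q)^m\leq CN^2\log(2+\omega\log N)
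\quad\text{and}\quad
VQ^n\sigma_A(Q)^m\geq\frac{1}{C\omega\log N},
\end{equation}
has Hausdorff dimension at least $mn-1/\log N$ in every nonempty open set.
\end{theorem}

We deduce Theorem \ref{theorem1} at once:

\begin{proof}
Take $m=d$ and $n=1$, so that $V=2v$ and $\omega<1$. Let $A$ satisfy \eqref{matrices}, and let $\xx$ be its only column. Then $\sigma_\xx=\sigma_A$, which gives the first inequality of \eqref{main}. The second follows by taking $\yy=\0$. For the third, let $Q'=\lfloor(Q-1)/2\rfloor$. Adding $Q'+1$ maps $\{-Q',\ldots,Q'\}$ into $\{1,\ldots,Q\}$, so by translating the target we get $\rho_\xx(Q)\leq\rho_A(Q')$. Since $Q'\geq Q/4$ for $Q\geq4$, the third inequality follows. Finally, \eqref{asymptotic} is a consequence of \eqref{volumebound} and \eqref{main}.
\end{proof}

Behind Theorem \ref{theorem2} is a general principle: a property which holds for most lattices can be made to hold, up to a small perturbation, along a whole orbit, and the meaning of ``most'' depends very little on the dimension. Let $X$ be the space of lattices of covolume one in $\R^N$, and let $\mu$ be its $\SL_N(\R)$-invariant probability measure. Following Dani \cite{Dani}, put
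\[
g_t=\begin{pmatrix}e^{t/m}\Id_m&0\\0&e^{-t/n}\Id_n\end{pmatrix},
\qquad
u_A=\begin{pmatrix}\Id_m&A\\0&\Id_n\end{pmatrix},
\qquad
\Lambda_A=u_A\Z^N.
\]
Linear maps will be measured in the operator norm.

\begin{definition}
The \emph{$\delta$-core} of a set $E\subset X$ is
\[
E_\delta=\{\Lambda\in X: h\Lambda\in E\text{ for all $h\in\SL_N(\R)$ with }\|h-\Id\|\leq\delta\}.
\]
\end{definition}

\begin{theorem}
\label{theorem3}
Suppose that $N\geq3$, and fix
\[
0<\delta\leq\frac12,\qquad 0<\eta\leq\frac{10^{-4}}{\omega\log(1/\delta)}\cdot
\]
Let $E\subset X$ be any Borel set with $\mu(E)\leq\eta$. Then the set
\begin{equation}
\label{survivors}
\{A\in\MM: g_j\Lambda_A\notin E_\delta\text{ for all sufficiently large }j\in\N\}
\end{equation}
has Hausdorff dimension at least $mn-1200\,\omega\eta$ in every nonempty open set.
\end{theorem}

The use of mixing to build orbits which avoid a given set goes back to Kleinbock and Margulis \cite{KM}. Quantitative versions for neighborhoods of the cusp were given by Broderick and Kleinbock \cite{BK} and Simmons \cite{Simmons}, and upper bounds on the dimension for general open sets by Kleinbock and Mirzadeh \cite{KMi}. In these results the constants, or the range of validity, depend on $m$ and $n$. What we need from Theorem \ref{theorem3} is that $E$ is arbitrary and that its measure may be as large as a constant times $1/(\omega\log N)$ when $\delta=1/N$. A hypothesis of this shape, which compares the measure of a bad set with the logarithm of a scale, is familiar from the work of Peres and Schlag on lacunary sequences \cite{PS}.

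\begin{remark*}
The codimension in Theorem \ref{theorem3} is optimal up to an absolute factor. Take $\delta=1/N$, and let $E$ be the set of lattices with a nonzero point in $rK$, where $Vr^N=\eta$. The argument of Section \ref{sectiontheorem2} shows that $\mu(E)\leq\eta$, and that each $A$ in \eqref{survivors} satisfies $VQ^n\sigma_A(Q)^m\geq\eta/e^2$ for all large $Q$. By \cite{Simmons}, the codimension of the set of all matrices with the latter property is asymptotic to $\omega\eta/(2e^2\zeta(N))$ as $\eta\to0$.
\end{remark*}

The uniformity in Theorem \ref{theorem3} comes from making every perturbation inside a single copy of $\SL_2(\R)$. This group has a spectral gap on $X$ which does not depend on $N$, and the gap produces an abundance of approximate orbits which miss $E$. Passing from an approximate orbit to a true one creates errors which commute with $g_t$ and therefore never decay. In $\SL_2(\R)$ these errors form a single real parameter, and we keep it near its starting value by choosing a sign at each step.

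\section{Proof of Theorem \ref{theorem3}}
\label{sectiontheorem3}

Choose unit vectors $\ee\in\R^m$ and $\ff\in\R^n$, together with linear functionals $\ee^*$ on $\R^m$ and $\ff^*$ on $\R^n$ of norm one such that $\ee^*(\ee)=\ff^*(\ff)=1$. We regard these as vectors and functionals on $\R^N$. Let $\Pi=\R\ee+\R\ff$. We embed $\SL_2(\R)$ in $\SL_N(\R)$ by letting it act on $\Pi$ in the basis $(\ee,\ff)$, and trivially on $\ker\ee^*\cap\ker\ff^*$. For $h=(h_{ik})\in\SL_2(\R)$ we then have
\begin{equation}
\label{normbound}
\|h-\Id\|\leq2\max\big(|h_{11}-1|,|h_{12}|,|h_{21}|,|h_{22}-1|\big)
\end{equation}
and
\begin{equation}
\label{conjugation}
g_thg_{-t}=\begin{pmatrix}h_{11}&e^{t/\omega}h_{12}\\ e^{-t/\omega}h_{21}&h_{22}\end{pmatrix}.
\end{equation}
We will use the following elements of $\SL_2(\R)$:
\[
u^+(\xi)=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\qquad
u^-(\xi)=\begin{pmatrix}1&0\\\xi&1\end{pmatrix},\qquad
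b(w,c)=\begin{pmatrix}1/w&0\\c&w\end{pmatrix}.
\]
Given a bounded interval $I$ of positive length $|I|$, define the averaging operators
\[
U_I^\pm\phi(\Lambda)=\frac1{|I|}\int_I\phi\big(u^\pm(\xi)\Lambda\big)\,d\xi.
\]
They preserve the space $L^2_0$ of functions of mean zero in $L^2(X,\mu)$. Our main tool is the following estimate. Its proof adapts Kazhdan's argument for the group $\SL_2(\R)\ltimes\R^2$ (\cite{Kazhdan}; see also \cite[Chapter V]{HT}).

\begin{lemma}
\label{lemmagap}
The norm of $U_I^+U_J^-$ on $L^2_0$ is at most $3(|I|\,|J|)^{-1/4}$.
\end{lemma}

\begin{proof}
Let $\pi(h)\phi(\Lambda)=\phi(h^{-1}\Lambda)$ be the unitary representation of $\SL_N(\R)$ on $L^2_0$. Since $N\geq3$, there is a nonzero functional $\lambda$ which vanishes on $\Pi$. The maps $n_\ww=\Id+\ww\otimes\lambda$ ($\ww\in\Pi$) form a closed subgroup of $\SL_N(\R)$ isomorphic to $\R^2$, and $hn_\ww h^{-1}=n_{h\ww}$ for $h\in\SL_2(\R)$. By the spectral theorem, there is a unique projection-valued measure $P$ on $\Pi$ such that
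\[
\pi(n_\ww)=\int_\Pi e^{i\det(\ww,\zz)}\,dP(\zz).
\]
Uniqueness implies that $\pi(h)P(B)=P(hB)\pi(h)$ for all $h\in\SL_2(\R)$ and all Borel sets $B\subset\Pi$. By Moore's theorem \cite{Moore}, every noncompact closed subgroup of $\SL_N(\R)$ acts ergodically on $X$. Hence $P(\{\0\})=0$.

Fix $r>0$, and partition $\Pi\setminus\{\0\}$ into the sets
\[
B=\{\zz\neq\0:|z_1|\leq r|z_2|\},\qquad B'=\{\zz:|z_1|>r|z_2|\}.
\]
For each $\zz\neq\0$, the set of $\xi$ with $\zz\in u^+(-\xi)B$ is given by $|z_1+\xi z_2|\leq r|z_2|$, so it has length at most $2r$. Thus for $\phi,\psi\in L^2_0$,
\begin{align*}
|\langle U_I^+P(B)\phi,\psi\rangle|
&\leq\frac1{|I|}\int_I\big|\big\langle\pi(u^+(-\xi))\phi,\,P(u^+(-\xi)B)\psi\big\rangle\big|\,d\xi\\
&\leq\|\phi\|_2\left(\frac1{|I|}\int_I\|P(u^+(-\xi)B)\psi\|_2^2\,d\xi\right)^{1/2}
\leq\left(\frac{2r}{|I|}\right)^{1/2}\|\phi\|_2\|\psi\|_2,
\end{align*}
where the last step is Fubini's theorem for the measure $\|P(\cdot)\psi\|_2^2$. Similarly, the set of $\xi$ with $\zz\in u^-(-\xi)B'$ has length at most $2/r$. Taking adjoints and repeating the computation gives
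\[
\|P(B')U_J^-\|=\|U^-_{-J}P(B')\|\leq\left(\frac{2}{r|J|}\right)^{1/2}.
\]
Now write $U_I^+U_J^-=U_I^+P(B)U_J^-+U_I^+P(B')U_J^-$, and take $r=(|I|/|J|)^{1/2}$. Each of the two terms has norm at most $\sqrt2\,(|I|\,|J|)^{-1/4}$.
\end{proof}

Now fix $\delta$, $\eta$, and $E$ as in Theorem \ref{theorem3}, and let
\[
\tau=\left\lfloor\frac1{100\eta}\right\rfloor,\qquad g=g_\tau,\qquad R=e^{\tau/\omega},\qquad\epsilon=\frac{\delta}{100},
\]
and $I_+=[0,\epsilon]$, $I_-=[-\epsilon,0]$. Since $\omega\geq2/3$, we have $\eta<1/100$ and thus $\tau\geq1/(200\eta)$. It follows that
\begin{equation}
\label{Rlarge}
\log R\geq\frac1{200\,\omega\eta}\geq50\log(1/\delta),
\qquad\text{and so}\qquad R\epsilon^2\geq10^6.
\end{equation}
We first find a set of lattices from which one can always continue for $\tau$ more steps, using a perturbation of either sign.

\begin{claim}
\label{claimS}
There is a Borel set $S\subset X$ with $\mu(S)\geq1/2$ with the following property. For each $\Lambda\in S$ and each choice of sign, there is a Borel set $\Xi\subset I_\pm$ of Lebesgue measure at least $\epsilon/8$ such that for all $\xi\in\Xi$:
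\begin{itemize}
\item[(i)] $g_ju^+(\xi)\Lambda\notin E$ for $j=0,\ldots,\tau-1$;
\item[(ii)] $u^-(\beta)gu^+(\xi)\Lambda\in S$ for some $\beta\in[0,\epsilon]$.
\end{itemize}
\end{claim}

\begin{proof}
Let $F=\bigcup_{j=0}^{\tau-1}g_{-j}E$, so that $\mu(F)\leq1/100$. Let
\[
S_0=\{\Lambda\in X:U^+_{I_\pm}\mathbf 1_F(\Lambda)\leq1/8\text{ for both signs}\}.
\]
By Markov's inequality, $\mu(S_0)\geq1-16/100$. For a bounded Borel function $\phi$, let
\[
T_\pm\phi(\Lambda)=\frac1{\epsilon^2}\int_{I_\pm}\int_0^\epsilon\phi\big(u^-(\beta)gu^+(\xi)\Lambda\big)\,d\beta\,d\xi.
\]
By \eqref{conjugation}, $T_\pm\phi=(U^+_{RI_\pm}U^-_{I_+}\phi)\circ g$. So by Lemma \ref{lemmagap} and \eqref{Rlarge}, the norm of $T_\pm$ on $L^2_0$ is at most $3(R\epsilon^2)^{-1/4}\leq1/10$.

Define recursively
\[
S_{k+1}=\{\Lambda\in S_0:T_\pm\mathbf 1_{S_k}(\Lambda)\geq1/4\text{ for both signs}\}.
\]
Since the operators $T_\pm$ are positive, these sets decrease. Suppose that $\mu(S_k)\geq1/2$. The variance of $\mathbf 1_{S_k}$ is at most $1/4$, so the function $T_\pm\mathbf 1_{S_k}$ has mean at least $1/2$ and variance at most $1/400$. By Chebyshev's inequality, it is less than $1/4$ on a set of measure at most $4/100$. Thus
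\[
\mu(S_{k+1})\geq1-\frac{16}{100}-2\cdot\frac4{100}\geq\frac12\cdot
\]
By induction, the set $S=\bigcap_kS_k$ satisfies $\mu(S)\geq1/2$.

Fix $\Lambda\in S$ and a sign. By dominated convergence, $T_\pm\mathbf 1_S(\Lambda)\geq1/4$. Hence the inner integral in the definition of $T_\pm\mathbf 1_S(\Lambda)$ is positive for a set of $\xi\in I_\pm$ of measure at least $\epsilon/4$, and these values of $\xi$ satisfy (ii). Since $\Lambda\in S_0$, condition (i) fails on a set of measure at most $\epsilon/8$.
\end{proof}

Next we join these orbit segments into true orbits.

\begin{claim}
\label{claimcantor}
For each $\Lambda_0\in S$, there is a set $\mathcal C\subset[-1,1]$ of Hausdorff dimension at least $1-1200\,\omega\eta$ with the following property. For all $s\in\mathcal C$ and all integers $t\geq0$, there exists $h\in\SL_2(\R)$ such that
\[
\|h-\Id\|\leq\delta/10\qquad\text{and}\qquad hg_tu^+(s)\Lambda_0\notin E.
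\]
\end{claim}

\begin{proof}
We construct a rooted tree. A vertex of generation $k$ is a tuple $(s,w,c,\Lambda)\in\R^3\times S$ satisfying
\begin{equation}
\label{invariant}
|w-1|\leq2\epsilon^2,\qquad|c|\leq2\epsilon,\qquad g^ku^+(s)\Lambda_0=b(w,c)\Lambda.
\end{equation}
The root is $(0,1,0,\Lambda_0)$.

Given a vertex of generation $k$, choose a sign such that $c\xi(w-1)\geq0$ for all $\xi\in I_\pm$. Let $\Xi\subset I_\pm$ be the set given by Claim \ref{claimS} for $\Lambda$ and this sign. For $\xi\in\Xi$, choose $\beta$ as in (ii) of that claim, and put
\begin{gather*}
w'=w-c\xi,\qquad\xi'=\frac{\xi}{ww'},\qquad s'=s+R^{-k}\xi',\\
c'=c/R-w'\beta,\qquad\Lambda'=u^-(\beta)gu^+(\xi)\Lambda\in S.
\end{gather*}
We check that $(s',w',c',\Lambda')$ satisfies \eqref{invariant} in generation $k+1$. By our choice of sign,
\[
|w'-1|\leq\max(|w-1|,|c\xi|)\leq2\epsilon^2,
\]
and therefore $|c'|\leq2\epsilon/R+(1+2\epsilon^2)\epsilon\leq2\epsilon$. Multiplying out matrices shows that $u^+(\xi')b(w,c)=b(w',c)u^+(\xi)$, and hence
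\begin{equation}
\label{onestep}
g^ku^+(s')\Lambda_0=u^+(\xi')g^ku^+(s)\Lambda_0=b(w',c)u^+(\xi)\Lambda.
\end{equation}
Applying $g$ and using \eqref{conjugation}, we get
\[
g^{k+1}u^+(s')\Lambda_0=b(w',c/R)u^-(-\beta)\Lambda'=b(w',c')\Lambda',
\]
as required.

A maximal $(24\epsilon/R)$-separated subset of $\Xi$ has at least $(\epsilon/8)/(48\epsilon/R)=R/384$ elements. We select $L=\lceil R/384\rceil$ of them, and declare the corresponding tuples to be the children of our vertex. On $I_\pm$ we have $d\xi'/d\xi=(w')^{-2}\in[1/2,2]$. So $|\xi'|\leq2\epsilon$, and the values of $s'$ at distinct children differ by at least $12\epsilon R^{-k-1}$.

Along an infinite branch of the tree, the first coordinates $s_k$ converge to a limit $s_\infty$, and
\begin{equation}
\label{tail}
|s_\infty-s_k|\leq2\epsilon\sum_{i\geq k}R^{-i}\leq4\epsilon R^{-k}.
\end{equation}
Let $\mathcal C\subset[-4\epsilon,4\epsilon]$ be the set of these limits. If two branches first differ in generation $k$, then their limits differ by at least $(12-8)\epsilon R^{-k}$. So the image of the uniform measure on branches gives mass at most $L^{-k}$ to any interval of length less than $4\epsilon R^{-k}$. By the mass distribution principle and \eqref{Rlarge},
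\[
\dim_H\mathcal C\geq\frac{\log L}{\log R}\geq1-\frac6{\log R}\geq1-1200\,\omega\eta.
\]

Finally, fix a branch and write $t=k\tau+j$ with $0\leq j<\tau$. We use the above notation for the step from generation $k$ to generation $k+1$ along this branch. By \eqref{conjugation} and \eqref{onestep},
\[
g_tu^+(s_\infty)\Lambda_0=u^+(\alpha)\,b(w',e^{-j/\omega}c)\,g_ju^+(\xi)\Lambda,
\qquad\alpha=e^{j/\omega}R^k(s_\infty-s_{k+1}).
\]
Here $|\alpha|\leq4\epsilon$ by \eqref{tail}, and $g_ju^+(\xi)\Lambda\notin E$ by (i) of Claim \ref{claimS}. Each entry of the matrix $u^+(\alpha)b(w',e^{-j/\omega}c)$ is within $5\epsilon$ of the corresponding entry of the identity. As its determinant is one, the same is true of its inverse $h$. By \eqref{normbound}, $\|h-\Id\|\leq10\epsilon=\delta/10$.
\end{proof}

It remains to pass from the lattices of $S$ to lattices of the form $\Lambda_A$. Let $\mathcal P$ be the group of block lower triangular matrices
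\[
z=\begin{pmatrix}z_1&0\\z_2&z_3\end{pmatrix}\in\SL_N(\R),
\]
and write $|z|=\|z_1-\Id\|+\|z_2\|+\|z_3-\Id\|$. Conjugation by $g_t$ multiplies $z_2$ by $e^{-t/\omega}$ and fixes the other blocks, so
\begin{equation}
\label{stable}
\|g_tzg_{-t}-\Id\|\leq|z|\qquad\text{for all }t\geq0.
\end{equation}
By Moore's theorem $g$ is ergodic, so almost every $\Lambda\in X$ satisfies $g^k\Lambda\in S$ for infinitely many $k\in\N$. The map $(z,A)\mapsto zu_A$ is a diffeomorphism from $\mathcal P\times\MM$ onto an open subset of $\SL_N(\R)$. By Fubini's theorem, we can therefore fix $z\in\mathcal P$ with $|z|<\delta/10$ such that for almost every $A\in\MM$,
\begin{equation}
\label{recurrence}
g^kz\Lambda_A\in S\text{ for infinitely many }k\in\N.
\end{equation}
Let
\[
Z=(z_1^{-1}\ee)\otimes(\ff^*\circ z_3)\in\MM\setminus\{0\},\qquad
\gamma=\ff^*(z_2z_1^{-1}\ee),\qquad
\varphi(\theta)=\frac{\theta}{1+\gamma\theta}\cdot
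\]
For small $\theta$, the matrix $z^{(\theta)}=u^+(\theta)\,z\,u_{-\varphi(\theta)Z}$ belongs to $\mathcal P$, because its upper right block is
\[
\big(\theta-(1+\gamma\theta)\varphi(\theta)\big)\,\ee\otimes(\ff^*\circ z_3)=0.
\]
Moreover, $z^{(\theta)}\to z$ as $\theta\to0$.

Suppose that $A$ satisfies \eqref{recurrence}. Choose $k$ such that $\Lambda_0=g^kz\Lambda_A\in S$, and so large that on the interval $|\theta|\leq R^{-k}$, the map $\varphi$ is bi-Lipschitz and $|z^{(\theta)}|<\delta/10$. Let $\mathcal C$ be the set given by Claim \ref{claimcantor}. Fix $s\in\mathcal C$, and let $\theta=R^{-k}s$ and $A'=A+\varphi(\theta)Z$. For every integer $j\geq k\tau$,
\[
g_{j-k\tau}u^+(s)\Lambda_0=g_ju^+(\theta)z\Lambda_A=\big(g_jz^{(\theta)}g_{-j}\big)\,g_j\Lambda_{A'}.
\]
By Claim \ref{claimcantor} and \eqref{stable}, the lattice $g_j\Lambda_{A'}$ is mapped to the complement of $E$ by a product of two elements of $\SL_N(\R)$, each within $\delta/10$ of the identity. Such a product is within $\delta$ of the identity. Thus $g_j\Lambda_{A'}\notin E_\delta$, and $A'$ belongs to the set \eqref{survivors}.

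Let $W$ be the intersection of \eqref{survivors} with a nonempty open set $O\subset\MM$. Since $k$ can be taken arbitrarily large, we have shown that
\[
\dim_H\big(W\cap(A+\R Z)\big)\geq1-1200\,\omega\eta\qquad\text{for almost every }A\in O.
\]
These lines form a set of positive measure in $\MM/\R Z$. By the slicing inequality for Hausdorff measures \cite[2.10.25]{Federer}, a subset of $\R^{mn}$ which meets a positive measure family of parallel lines in sets of dimension at least $a$ has dimension at least $mn-1+a$. So $\dim_HW\geq mn-1200\,\omega\eta$, which completes the proof of Theorem \ref{theorem3}.

\section{Proof of Theorem \ref{theorem2}}
\label{sectiontheorem2}

\begin{convention*}
We write $a\lesssim_\times b$ if $a\leq Cb$ for an absolute constant $C$. In particular, $C$ may not depend on $m$, $n$, or the norms.
\end{convention*}

We use two results on random lattices. The first is a consequence of Siegel's mean value theorem \cite{Siegel}: for every Borel set $B\subset\R^N$,
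\begin{equation}
\label{siegel}
\mu\{\Lambda\in X:\Lambda\text{ has a nonzero point in }B\}\leq\Vol(B).
\end{equation}
The second concerns the covering density $\Theta_K(\Lambda)=\min\{\Vol(rK):\Lambda+rK=\R^N\}$.

\begin{theorem}[{\cite[Theorem 1.2]{ORW}}]
\label{theoremORW}
There are absolute constants $c_1,c_2,c_3,c_4>0$ such that for every $N$, every convex body $K\subset\R^N$, and every $M\in[c_3N^2,c_4N^3]$,
\[
\mu\{\Lambda\in X:\Theta_K(\Lambda)>M\}<c_1e^{-c_2M/N^2}.
\]
\end{theorem}

Let
\[
\delta=\frac1N,\qquad\eta=\frac{10^{-4}}{\omega\log N},\qquad M=C_0N^2\log(1/\eta).
\]
If the absolute constant $C_0$ is large enough, then
\begin{equation}
\label{quantile}
\mu\{\Lambda\in X:\Theta_K(\Lambda)>M\}\leq\eta/2.
\end{equation}
Indeed, since $1\leq\log(1/\eta)\lesssim_\times\log N$, Theorem \ref{theoremORW} gives absolute constants $C_0$ and $N_0$ such that \eqref{quantile} holds for all $N\geq N_0$. If $N<N_0$, then $\eta$ takes only finitely many values. By John's theorem, after a linear change of coordinates of determinant one, $K$ contains a Euclidean ball $B$ of volume at least $N^{-N/2}V$, and then $\Theta_K\leq N^{N/2}\Theta_B$. As $\Theta_B$ is finite everywhere and does not depend on the norms, \eqref{quantile} holds in these cases too after increasing $C_0$.

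Define $r_1,r_2>0$ by $Vr_1^N=\eta/2$ and $Vr_2^N=M$, and let
\[
E=\{\Lambda\in X:\Lambda\cap r_1K\neq\{\0\}\ \text{ or }\ \Lambda+r_2K\neq\R^N\}.
\]
By \eqref{siegel} and \eqref{quantile}, $\mu(E)\leq\eta$. Since $1200\,\omega\eta\leq1/\log N$, Theorem \ref{theorem3} reduces us to showing that every $A$ in the set \eqref{survivors} satisfies \eqref{matrices}.

Fix such an $A$. For every large $j\in\N$, there exists $h\in\SL_N(\R)$ with $\|h-\Id\|\leq\delta$ and $hg_j\Lambda_A\notin E$. We have $hK\subset(1+\delta)K$ and $h^{-1}K\subset(1-\delta)^{-1}K$. So if $a_1=r_1/(1+\delta)$ and $a_2=r_2/(1-\delta)$, then for all large $j$,
\begin{equation}
\label{packcover}
\Lambda_A\cap g_{-j}(a_1K)=\{\0\},\qquad\Lambda_A+g_{-j}(a_2K)=\R^N.
\end{equation}
Because $\delta=1/N\leq1/3$, we have $Va_1^N\geq\eta/(2e)$ and $Va_2^N\leq4M$. Note that $\Lambda_A$ consists of the vectors $(A\qq-\pp,\qq)$, and that
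\[
g_{-j}(aK)=\{(\yy,\zz):\|\yy\|\leq ae^{-j/m},\ \|\zz\|\leq ae^{j/n}\}.
\]

Now fix $Q$ large. First choose $j$ so that $a_2e^{j/n}\leq Q<a_2e^{(j+1)/n}$. For each $\yy\in\R^m$, applying the second equation of \eqref{packcover} to the point $(\yy,\0)$ gives $(\pp,\qq)$ with $\|\qq\|\leq Q$ and $\|A\qq-\pp-\yy\|\leq a_2e^{-j/m}$. Thus
\[
VQ^n\rho_A(Q)^m\leq eVa_2^N\leq4eM\lesssim_\times N^2\log(2+\omega\log N).
\]
On the other hand, choose $j$ so that $a_1e^{(j-1)/n}<Q\leq a_1e^{j/n}$. By the first equation of \eqref{packcover}, we have $\|A\qq-\pp\|>a_1e^{-j/m}$ whenever $0<\|\qq\|\leq Q$. Thus
\[
VQ^n\sigma_A(Q)^m\geq\frac{Va_1^N}{e}\geq\frac{\eta}{2e^2}=\frac{10^{-4}}{2e^2\,\omega\log N}\cdot
\]
This proves \eqref{matrices}, and with it Theorem \ref{theorem2}.

\end{document}
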